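\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Xo}{X^{\mathrm{o}}}
\newcommand{\Yo}{Y^{\mathrm{o}}}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\La}{\Lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
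\newcommand{\diag}{\operatorname{diag}}
\newcommand{\divi}{\operatorname{div}}

\begin{document}

\title[Just-likely intersections]{Just-likely intersections on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the just-likely intersection conjecture for unitary Shimura varieties
of signature $(n,1)$ in characteristic $p$: for any two generically ordinary
subvarieties of complementary dimension, the pairs of isogenous points are
Zariski dense in their product.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

The just-likely intersection conjecture, formulated at an AIM workshop and
recorded in \cite[Conj.~1]{AHS} and \cite[Conj.~1]{As}, predicts that two
generically ordinary subvarieties of complementary dimension in a simple Shimura
variety of characteristic $p$ meet densely up to isogeny. In this paper we prove
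it for unitary Shimura varieties of signature $(n,1)$, in all dimensions and at
all primes of good reduction.

Let $F$ be a CM field with maximal totally real subfield $F^+$, and let
$n\geq 2$. Fix a Hermitian space of dimension $n+1$ over $F$ which has signature
$(n,1)$ at one real place of $F^+$ and is definite at the others. Let $p$ be a
prime, unramified in $F$, at which this space has a self-dual lattice, and let
$k$ be an algebraic closure of $\Fp$. We denote by $X$ the special fiber over
$k$, at any place above $p$, of the associated PEL moduli space
\cite[\S5]{Ko} with neat prime-to-$p$ level. It is smooth of dimension $n$ and
carries an abelian scheme $A$ with an action of $\cO_F$. We call two points
$x,y\in X(k)$ {\em isogenous} if $A_x$ and $A_y$ are $\cO_F$-linearly isogenous.
An irreducible subvariety of $X$ is {\em generically ordinary} if it contains a
point $x$ with $A_x$ ordinary.

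\begin{Thm}\label{T:main}
Let $V,W\subset X$ be generically ordinary irreducible subvarieties such that
$\dim V+\dim W\geq n$.

Then the set of isogenous pairs $(x,y)\in V(k)\times W(k)$ is Zariski dense in
$V\times W$.
\end{Thm}

The subvarieties need not be proper or special, and nothing is assumed about
their monodromy.

When one of the subvarieties is a point, the conjecture follows from the density
of ordinary Hecke orbits \cite{Ch,MST,vH}. The case of a curve and a special
divisor on an orthogonal Shimura variety is treated in \cite{MST,Ta}; see
\cite{JSY} for non-ordinary curves. Asvin G., He and Shankar \cite{AHS} proved
the conjecture for two proper curves, one of them ample, on a Hilbert modular
surface at a split prime. For products of modular curves see
\cite[Prop.~7.3]{CO} and \cite{As}, and for the analogue over $\mathbb{C}$ see
\cite{TT}. None of these results in characteristic $p$ covers a simple Shimura
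variety and two subvarieties of dimension greater than one. Our proof uses
isogenies of degree divisible by $p$, as do \cite{CO,As,AHS}. It does not
give the variant of the conjecture, stated in \cite{JSY}, in which only
prime-to-$p$ isogenies are allowed.

We record one consequence, which concerns special cycles of arbitrary
codimension.

\begin{Cor}\label{C:cm}
Let $F$ be imaginary quadratic, and let $E_0$ be an elliptic curve over $k$ with
complex multiplication by $\cO_F$. If $V\subset X$ is a generically ordinary
irreducible subvariety of dimension $a$, then the points $x\in V(k)$ such that
$E_0^a$ is an isogeny factor of $A_x$ are Zariski dense in $V$.
\end{Cor}

\begin{proof}
By \ref{E:pdiv}(a) below, $p$ splits in $F$. Split off from the Hermitian space
a definite subspace of dimension $a$, compatibly with the lattice at $p$, so that
the complement has signature $(n-a,1)$. The reduction of the corresponding Shimura
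subvariety has dimension $n-a$, and its ordinary locus is dense because $p$
splits. Over it, $E_0^a$ is an isogeny factor of $A$. Now apply
Theorem~\ref{T:main} to $V$ and a component $W$ of this reduction.
\end{proof}

Here is an outline of the proof. We may assume that $a:=\dim V\leq n/2$ and
$\dim W=n-a$. The ordinary locus of $X$ has $n$ Serre--Tate parameters. On an
Igusa cover there is a map $\Phi_m$, given by an isogeny, which raises $a$ of
them to the power $p^m$ and leaves the others unchanged. We study the graphs
$\Gm$ of the prime-to-$p$ Hecke translates of $\Phi_m|_V$.

The main step is a \L{}ojasiewicz inequality which is uniform in $\Gm$. The
differential of $\Phi_m$ does not depend on $m$, and the ramification of the cover
on which $\Phi_m$ is defined is bounded by the Hasse invariant of the image point.
Therefore Newton's method turns any arc on $\Gm$ that passes close enough to
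$V\times W$ into an isogenous pair. If isogenous pairs are not dense, this
produces a divisor $D$, dominating $V\times W$, on a fixed blow-up of a cover of
$V\times X$, such that no general $\Gm$ meets $D$.

Next, we use the map that raises the other $n-a$ parameters to the power $p^m$
to construct a nef divisor $M$. Its relevant intersection number with $D$ is
bounded below independently of $m$, while its degree on a suitable $\Gm$ is only
$O(p^{-m})$ times the degree of $\Gm$. By Siu's inequality, a general subvariety
on which $M$ is so small has to meet $D$. This is the desired contradiction.

Section~1 contains the consequence of Siu's inequality that we need. Section~2
collects facts about $X$, and Section~3 estimates the growth of degrees under
$p$-power isogenies. The \L{}ojasiewicz inequality is proved in Section~4, and
Theorem~\ref{T:main} in Section~5.

Several ideas come from earlier work. Frobenius twists were used to produce
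isogenous points by Chai and Oort \cite{CO}, and partial Frobenius maps in
\cite{As,AHS}. Separating all Frobenius twists from a fixed locus by a single
blow-up is a technique of Pink \cite{Pi} and Varshavsky \cite{Va}. The use of
Siu's inequality in Section~1 follows Yuan's proof of equidistribution
\cite{Yu}. Lemma~\ref{L:hasse} is a form of Fargues' inequalities for degrees of
finite flat group schemes \cite{Fa1}, and Lemma~\ref{L:newton} is a version of
Newton's lemma in the style of Tougeron and Elkik \cite{El}.

\section{Subvarieties that avoid a divisor}

\begin{Emp}\label{E:conv}
{\bf Notation.} (a) A {\em variety} is an integral separated scheme of finite type
over $k$. Divisors are Cartier, possibly with rational coefficients, and we use
the same letter for a divisor and its pullbacks. We write $D\leq D'$ if $D'-D$ is
effective. If $D_i\leq D_i'$, $i=1,\dots,r$, are nef divisors on a projective
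variety of dimension $r$, then $D_1\cdots D_r\leq D'_1\cdots D'_r$.

(b) Set $R:=k[[t]]$ and $K:=k((t))$, with valuation $\nu$. An {\em arc} is an
$R$-point. A $K$-point $z$ of a projective variety extends to an arc. We denote by
$\nu_z(\cI)$ and $\nu_z(D)$ the order along this arc of an ideal sheaf $\cI$, and
of a divisor $D$ whose support does not contain $z$. On a normal projective
variety, $D\leq D'$ as soon as $\nu_z(D)\leq\nu_z(D')$ for all $K$-points $z$ of
some dense open subset.
\end{Emp}

\begin{Emp}\label{E:siu}
{\bf Siu's inequality.} Let $Q$ be an integral projective scheme of dimension $r$
over an infinite field, and let $B_1,B_2$ be nef divisors on $Q$ with
$B_1^r>rB_1^{r-1}\cdot B_2$. Then a positive multiple of $B_1-B_2$ has a non-zero
section. See \cite[Thm~2.2.15]{Lz}; the proof there is a count of sections, which
works over any infinite field.
\end{Emp}

\begin{Prop}\label{P:siu}
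Let $P$ be a projective variety of dimension $n+a$, where $a\geq1$. Let $L$ be a
base point free divisor on $P$, let $D$ be an effective divisor, and let $B$ be an
ample divisor such that $B+D$ is nef. For every $\gamma>0$ there is $\eps>0$ with
the following property.

Let $f:P'\to P$ be a surjective generically finite morphism of projective
varieties, and let $M$ be a nef divisor on $P'$ such that
\[
M\leq B\qquad\text{and}\qquad M^n\cdot L^{a-1}\cdot D\geq\gamma\deg f.
\]
Then there is a closed subset $\Xi\subsetneq P'$ such that every closed subvariety
$\Gm\subset P'$ of dimension $a$, disjoint from $f^{-1}(D)$ and not contained in
$\Xi$, satisfies
\[
M\cdot L^{a-1}\cdot\Gm\geq\eps\,B\cdot L^{a-1}\cdot\Gm.
\]
\end{Prop}

\begin{proof}
Let $S$ be the affine space of $(a-1)$-tuples of sections of $\cO_P(L)$, and let
$\cP\subset P'\times S$ be their common zero scheme. Since $L$ is base point free,
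$\cP\to P'$ is a vector bundle. In particular, $\cP$ is integral. Its fiber $Q$
over the generic point of $S$ has class $L^{a-1}$, so it is non-empty by our
assumption. Thus $Q$ is an integral projective scheme of dimension $n+1$ over
$k(S)$. Likewise, for a closed subvariety $\Gm\subset P'$ of dimension $a$, the
generic fiber $Q_\Gm\subset Q$ of $\cP|_\Gm\to S$ has class $L^{a-1}\cdot\Gm$, and
is either empty or an integral curve.

For a rational number $0<s\leq1$, set $B_1:=M+s(B+D)$ and $B_2:=(s+s^2)B$. Since
$M\leq B$, every monomial in the nef divisors $M$, $B$, $B+D$, $L$ is bounded by the
monomial obtained by replacing $M$ with $B$, which is $\deg f$ times an
intersection number on $P$. Hence there is $C>0$, depending only on $P,L,D,B$,
such that on $Q$ we have $M^n\cdot B\leq C\deg f$ and
\[
B_1^n\cdot B_2\leq(s+s^2)(M^n\cdot B+Cs\deg f).
\]
On the other hand, $B_1^{n+1}\geq(n+1)s\,M^n\cdot(B+D)$. Therefore
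\[
B_1^{n+1}-(n+1)B_1^n\cdot B_2\geq(n+1)(\gamma s-3Cs^2)\deg f.
\]
Fix $s<\gamma/3C$, and set $\eps:=s^2$. By \ref{E:siu}, a positive multiple of
$B_1-B_2=M+sD-\eps B$ has a non-zero section $\sigma$ on $Q$.

Let $\mathcal{Z}\subsetneq\cP$ be the closure of the zero locus of $\sigma$, and let
$\Xi\subset P'$ be the complement of the image of $\cP\sm\mathcal{Z}$. This is a
proper closed subset. If $\Gm\not\subset\Xi$, then $\cP|_\Gm\not\subset\mathcal{Z}$,
so either $Q_\Gm$ is empty or $\sigma$ does not vanish identically on it. In both
cases $(M+sD-\eps B)\cdot L^{a-1}\cdot\Gm\geq0$. If $\Gm$ is disjoint from
$f^{-1}(D)$, then the term with $D$ vanishes.
\end{proof}

\section{The Shimura variety}

From now on we assume that the ordinary locus $\Xo\subset X$ is non-empty, since
otherwise there is nothing to prove.

\begin{Emp}\label{E:pdiv}
{\bf The $p$-divisible group.} (a) The bundle $\Lie A$ is a sum of eigenspaces,
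indexed by the homomorphisms $\sigma:\cO_F\to k$. For one conjugate pair
$\{\tau,\ov\tau\}$ their ranks are $1$ and $n$, and all other ranks are $0$ or
$n+1$. At an ordinary point, Verschiebung is bijective on the Lie algebra, so the
rank depends only on the prime $\ker\sigma$. As $n\geq2$, it follows that
$\mathfrak{p}:=\ker\tau$ has residue field $\Fp$, and that
$\mathfrak{p}\neq\ov{\mathfrak{p}}$.

Thus $\cG:=A[\mathfrak{p}^\infty]$ has dimension $1$ and height $n+1$, the group
$A[\ov{\mathfrak{p}}^\infty]$ is its dual, and the other factors of $A[p^\infty]$
are \'etale or multiplicative. By the Serre--Tate theorem, the completion of $X$
at a closed point $x$ is the universal deformation space of $\cG_x$ in
characteristic $p$ (compare \cite[Ch.~III]{HT}).

(b) Let $\omega$ be the cotangent line bundle of $\cG$, and let $H\subset X$ be the
divisor of the Hasse invariant $\Ver^*:\omega\to\omega^{p}$. Then $\Xo=X\sm H$.

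(c) Let $x\in X(S)$, and let $\beta:\cG'\to\cG_x$ be an isogeny over $S$. Take
$\beta$ at $\mathfrak{p}$, the inverse of its dual at $\ov{\mathfrak{p}}$, and the
identity at all other primes. This defines an $\cO_F$-linear quasi-isogeny
$A'\to A_x$, along which the polarization and the level structure pull back. We
obtain a point $x'\in X(S)$ with $\cG_{x'}=\cG'$.
\end{Emp}

\begin{Emp}\label{E:comp}
{\bf Compactifications.} (a) We use the following facts from
\cite[Thm~6.4.1.1, 7.2.4.1, 7.3.3.4]{La} (see also \cite[\S2]{Ho}). There is a
normal projective scheme $X^*\supset X$, obtained by adding finitely many cusps, on
which the Hodge line bundle of $A$ is ample. There is a smooth projective scheme
$\ov X\to X^*$, isomorphic to $X^*$ over $X$, such that $\partial:=\ov X\sm X$ is a
smooth divisor. The scheme $A$ extends to a semi-abelian scheme over $\ov X$, whose
fibers over $\partial$ have non-trivial toric part. If $F^+\neq\mathbb{Q}$, then
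$X=X^*=\ov X$.

In particular, a point of $X$ over a discretely valued field specializes to a cusp
if and only if its abelian variety has bad reduction. This condition is invariant
under isogeny.

(b) Over $\partial$ the toric part has signature $(1,1)$, so the abelian part has
definite signature and is ordinary. Hence the Hasse invariant of $A$ does not vanish
on $\partial$. Its divisor is $2H$, because a $p$-divisible group and its dual have
the same Hasse invariant \cite[Prop.~2]{Fa2}. Therefore $H$ is an ample divisor on
$X^*$, which does not pass through the cusps.
\end{Emp}

\begin{Emp}\label{E:lat}
{\bf Lattices and Igusa covers.} (a) Let $N_m$ be the kernel of
$\Ver^m:\cG^{(p^m)}\to\cG$. Over $\Xo$, let $T$ be the Tate module of the \'etale
quotient of $\cG$. It is a $\Zp$-local system of rank $n$, and $N_m=T/p^mT$.

For $x\in\Xo(S)$ and a local system $\La$ on $S$ with $p^mT\subset\La\subset T$, set
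\[
\cG_\La:=\cG_x^{(p^m)}/(\La/p^mT).
\]
Then $\Ver^m$ induces an \'etale isogeny $\beta:\cG_\La\to\cG_x$, which identifies
the \'etale Tate module of $\cG_\La$ with $\La$. We denote by $x_\La\in\Xo(S)$ the
point given by \ref{E:pdiv}(c). It does not depend on $m$, and
$(x_\La)_{\La'}=x_{\La'}$ for $\La'\subset\La$.

(b) Let $I_m\to\Xo$ be the finite \'etale scheme of bases $e_1,\dots,e_n$ of
$T/p^mT$. For a point $x$ of $I_m$, the point $x_\La$ is defined for every lattice
$p^m\Zp^n\subset\La\subset\Zp^n$.

(c) The preimage in $I_m$ of a connected component of $X$ is irreducible. Indeed, by
\cite[Thm~7.3]{Ti}, the monodromy of $T$ on the ordinary locus of the universal
deformation of a connected one-dimensional $p$-divisible group of height $n+1$ is
$\GL_n(\Zp)$. So it is enough to find, on each component, a point where $\cG$ is
connected. Let $X_j$ be the reduced closed subset where $\cG$ has \'etale height at
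most $n-j$. Then $X_{j+1}\subset X_j$ is the zero set of a section of
$\omega^{p^{j+1}-1}$, namely of the leading coefficient of $[p]$. By
\ref{E:comp}(b), $X_1$ is projective and meets every component, and $\omega$ is ample
on it. Hence $X_n$ meets every component as well.
\end{Emp}

\begin{Emp}\label{E:hecke}
{\bf Hecke correspondences.} (a) The scheme $X$ is a finite disjoint union of special
fibers of the canonical integral model of a Shimura variety. They are permuted
transitively by automorphisms which do not change $A$ or the action of $\cO_F$
\cite[\S8]{Ko}. By a {\em Hecke correspondence} we mean a usual prime-to-$p$ Hecke
correspondence, composed with such an automorphism.

Thus a Hecke correspondence is a pair of finite \'etale maps
$\rho_1,\rho_2:X'\to X$, where $\rho_1$ forgets part of a deeper prime-to-$p$ level
structure, together with an $\cO_F$-linear prime-to-$p$ quasi-isogeny
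$\rho_1^*A\to\rho_2^*A$. It identifies $\rho_1^*\cG$ with $\rho_2^*\cG$. Hence it
lifts to a correspondence $\rho_1,\rho_2:I'_m\to I_m$, and it preserves the order of
$H$ along $K$-points.

(b) By van Hoften's theorem \cite[Thm~I]{vH}, the Hecke orbit of every point of
$\Xo(k)$ is Zariski dense in $X$.
\end{Emp}

\begin{Emp}\label{E:ks}
{\bf Differentials.} (a) The Kodaira--Spencer map of $\cG$ and the Hodge--Tate map
$T\to\omega_{\cG^\vee}$ give an isomorphism
\[
\xi:(T/pT)\otimes_{\Fp}\omega\to\Omega^1_{\Xo}.
\]
In Serre--Tate coordinates, it sends $\lambda\in T$ to $d\log q(\lambda)$
\cite[Thm~3.7.1]{Ka}. Both maps are functorial in $\cG$. Hence $\xi$ is preserved by
Hecke correspondences, and in the situation of \ref{E:lat}(a) we have
\begin{equation}\label{Eq:ks}
x_\La^*\,\xi(\lambda\otimes\beta^*\varpi)=x^*\xi(\lambda\otimes\varpi)
\end{equation}
for all local sections $\lambda$ of $\La$ and $\varpi$ of $x^*\omega$.

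(b) \'Etale locally on $\Xo$, the bundle $\omega$ has a generator $\varpi$ with
$\Ver^*\varpi=\varpi^{p}$. It is unique up to $\Fp^\times$, and \'etale isogenies
preserve such generators. Thus \'etale locally on $I_1$ we obtain a basis
$\xi_i:=\xi(e_i\otimes\varpi)$ of $\Omega^1$, well defined up to a common factor in
$\Fp^\times$.
\end{Emp}

\section{Growth of the Hasse divisor}

\begin{Lem}\label{L:hasse}
Let $x\in I_m(K)$. For a lattice $p^m\Zp^n\subset\La\subset\Zp^n$, set
$h(\La):=\nu_{x_\La}(H)$. Then

(a) $h(\La')\geq h(\La)$ if $\La'\subset\La$;

(b) $h(p^j\Zp^n)=p^jh(\Zp^n)$ for $0\leq j\leq m$;

(c) $h(\La\cap\La')\leq h(\La)+h(\La')$.
\end{Lem}

\begin{proof}
If $A_x$ has bad reduction, then $h=0$ by \ref{E:comp}. Otherwise $\cG_x$ extends to
$R$, and $\cG_\La$ extends to the quotient of $\cG_x^{(p^m)}$ by the closure of
$\La/p^m\Zp^n$. For $\La'\subset\La$, let $b\in R$ be the derivative of the isogeny
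$\cG_{\La'}\to\cG_\La$. Since isogenies commute with Verschiebung, we have
\begin{equation}\label{Eq:b}
h(\La')-h(\La)=(p-1)\nu(b).
\end{equation}
This implies (a). Assertion (b) holds because $\cG_{p^j\Zp^n}=\cG_x^{(p^j)}$.

For a non-zero torsion point $u\in\cG_{\La'}(R)$, let $\nu(u)$ be the largest
$r\geq0$ such that $u\equiv0\bmod t^r$. The generic fiber of the kernel of
$\cG_{\La'}\to\cG_\La$ is the constant group $\La/\La'$. So the Weierstrass
preparation theorem gives $\nu(b)=\sum_u\nu(u)$, where $u$ runs over the non-zero
elements of $\La/\La'$.

Now let $\La$ and $\La'$ be arbitrary. The isogeny $\cG_{\La\cap\La'}\to\cG_{\La'}$
maps $\La/(\La\cap\La')$ bijectively onto $(\La+\La')/\La'$, and it does not decrease
$\nu(u)$. Hence \eqref{Eq:b} gives
\[
h(\La\cap\La')-h(\La)\leq h(\La')-h(\La+\La')\leq h(\La').\qedhere
\]
\end{proof}

\begin{Emp}\label{E:HLa}
{\bf Notation.} Let $Z$ be a variety with a morphism to $I_m$. Choose a normal
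projective birational model of $Z$ on which the finitely many maps $x\mapsto x_\La$
extend to morphisms to $X^*$, and let $H_\La$ be the pullback of $H$ under such a
map. These divisors are effective and nef, and $H_{\Zp^n}=H$. By
\ref{E:conv}(b), they satisfy the three relations of Lemma~\ref{L:hasse}.

Their intersection numbers do not depend on the model, and we denote them by
$H_{\La_1}\cdots H_{\La_r}\cdot Z$, where $r=\dim Z$. If $Z$ is a disjoint union of
varieties, we sum over the components.
\end{Emp}

\begin{Prop}\label{P:growth}
Let $Z_1\subset I_1$ be a smooth subvariety of dimension $r$, let $m'\geq m\geq1$,
and let $Z\subset I_{m'}$ be the preimage of $Z_1$. For a subset
$\Sigma\subset\{1,\dots,n\}$ with $r$ elements, let $\La$ be the lattice of those
$\lambda\in\Zp^n$ for which $\lambda_i\equiv0\bmod p^m$ for all $i\in\Sigma$. Then
\[
H_\La^r\cdot Z\geq(p^{m-1}/n)^r\,H^r\cdot Z.
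\]
\end{Prop}

\begin{proof}
Let $e_i^*$ be the coordinate forms on $(\mathbb{Z}/p^{m'})^n$, and let
$\mathcal{L}_i$ be the set of linear forms congruent to $e_i^*$ modulo $p$. For
$\ell\in\mathcal{L}_i$, let $H_\ell$ be the divisor attached to the lattice
$\{\lambda:\ell(\lambda)\equiv0\bmod p^m\}$. Let $\ov H_i$ be the average of $H_\ell$
over $\ell\in\mathcal{L}_i$.

We claim that $\ov H_i\geq(p^{m-1}/n)H$. For $\ell\in\mathcal{L}_i$, consider the $n$
forms $\ell$ and $\ell+pe_j^*$, $j\neq i$. They belong to $\mathcal{L}_i$, and the
intersection of their lattices is contained in $p^{m-1}\Zp^n$. By
Lemma~\ref{L:hasse}, the sum of the $n$ corresponding divisors is at least
$p^{m-1}H$. Averaging over $\ell$, we get the claim.

The kernel of $\GL_n(\mathbb{Z}/p^{m'})\to\GL_n(\Fp)$ acts on $Z$. It permutes the
tuples $(\ell_1,\dots,\ell_n)\in\prod_i\mathcal{L}_i$ transitively. Thus for every
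such tuple, the lattice
\[
\La':=\{\lambda:\ell_i(\lambda)\equiv0\bmod p^m\text{ for all }i\in\Sigma\}
\]
satisfies $H_{\La'}^r\cdot Z=H_\La^r\cdot Z$. By Lemma~\ref{L:hasse}(a), we have
$H_{\La'}\geq H_{\ell_i}$ for $i\in\Sigma$. Hence
$H_\La^r\cdot Z\geq\prod_{i\in\Sigma}H_{\ell_i}\cdot Z$. Averaging over all tuples,
we get $H_\La^r\cdot Z\geq\prod_{i\in\Sigma}\ov H_i\cdot Z$, and the assertion follows
from the claim.
\end{proof}

\section{Main technical result}

We begin with two elementary lemmas.

\begin{Lem}\label{L:linalg}
Let $1\leq a\leq n/2$, and let $N,N'\subset k^n$ be subspaces of dimensions $n-a$ and
$a$. Then there is an $n\times n$ matrix $\theta$ over $\Fp$ of rank $n-a$ such that
$N\oplus\theta(N')=k^n$.
\end{Lem}

\begin{proof}
Let $\delta(\theta)$ be the determinant of the map $N'\to k^n/N$ induced by $\theta$,
in some fixed bases. There is a coordinate projection $k^n\to k^a$ which is injective
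on $N'$, and a coordinate embedding $k^a\to k^n$ whose image is complementary to $N$.
Their composition has rank $a$ and $\delta\neq0$.

It remains to show that if $\delta(\theta)\neq0$ and $\theta$ has rank $r\leq n-2$,
then the rank can be increased by one. Choose a linear form $\ell$ on $\Fp^n$ which
does not vanish on $\ker\theta$, and vectors $u_1,u_2\in\Fp^n$ which are independent
modulo the image of $\theta$. For $u\in\{u_1,u_2,u_1+u_2\}$, the matrix $\theta+u\ell$
has rank $r+1$. The function $u\mapsto\delta(\theta+u\ell)$ is affine and is non-zero
at $u=0$. So it cannot vanish at all three of these vectors.
\end{proof}

\begin{Lem}\label{L:newton}
Let $Y$ be a scheme of finite type over $k$, let $f:Y\to\mathbb{A}^n$ be a morphism,
and let $z\in Y(R)$ be an arc at whose generic point $f$ is \'etale. Assume that a
non-zero element $c\in R$ kills $z^*\Omega_{Y/\mathbb{A}^n}$, and that
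$f(z)\equiv0\bmod c^2t^r$ for some $r\geq1$.

Then there is $z'\in Y(R)$ such that $f(z')=0$ and $z'\equiv z\bmod t^r$.
\end{Lem}

\begin{proof}
We may assume that $Y$ is closed in $\mathbb{A}^n\times\mathbb{A}^N$, with coordinates
$(v,w)$, and that $f$ is the first projection. Write $z=(v_0,w_0)$. By the assumption
on $c$, there are $R$-linear combinations $\varphi=(\varphi_1,\dots,\varphi_N)$ of
equations of $Y$ such that $\partial\varphi/\partial w$ at $z$ is $c$ times the
identity matrix. Then
\[
c^{-2}\varphi(v_0+c^2v,\,w_0+cw)=w+(\text{linear terms in }v)+(\text{higher order terms})
\]
has coefficients in $R$. Hence this system has a unique solution
$w(v)\in K[[v]]^N$ with $w(0)=0$, and $w(v)$ has coefficients in $R$.

Since $f$ is \'etale at the generic point of $z$, the full system of equations of $Y$
also has a formal solution over $K$ through this point. By uniqueness, it is
$(v_0+c^2v,\,w_0+cw(v))$. Substituting $v=-v_0/c^2\in t^rR^n$, we get $z'$.
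\end{proof}

\begin{Emp}\label{E:setup}
{\bf Set-up.} (a) Let $1\leq a\leq n/2$, and let $V,W\subset\Xo$ be smooth locally
closed subvarieties of dimensions $a$ and $n-a$. Let $I_m^0\subset I_m$ be the
preimage of the connected component of $X$ containing $W$. It is irreducible by
\ref{E:lat}(c).

(b) For a point of $I_1$ over $V$ or $W$, the basis $\xi_1,\dots,\xi_n$ identifies the
conormal space of $V$ or $W$ with a subspace $N_V$ or $N_W$ of $k^n$. Choose one point
over $V$ and one over $W$, and apply Lemma~\ref{L:linalg} to $N_V$ and $N_W$. Changing
the two bases by elements of $\GL_n(\Fp)$, we can arrange that
\begin{equation}\label{Eq:trans}
N_V\oplus\theta(N_W)=k^n,\qquad\text{where }\theta=\diag(0^{a},1^{n-a}).
\end{equation}
Let $V_1,W_1\subset I_1$ be the connected components of the preimages of $V$ and $W$
which contain the resulting points. Then \eqref{Eq:trans} holds on a dense open subset
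of $V_1\times W_1$. We denote by $V_m,W_m\subset I_m$ the full preimages of $V_1$ and
$W_1$.

(c) Choose normal projective compactifications $\ov V_1\supset V_1$ and
$\ov I_1\supset I_1^0$ such that the projections to $X$ extend to morphisms
$\ov V_1\to\ov X$ and $\ov I_1\to X^*$. Set $P_0:=\ov V_1\times\ov I_1$. We denote by
$H_x$ and $\partial_x$ the pullbacks of $H$ and $\partial$ from the first factor, and by
$H_y$ the pullback of $H$ from the second. Let $\cI$ be the ideal sheaf of the closure
of $W$ in $X^*$, and also its inverse image from the second factor.
\end{Emp}

\begin{Emp}\label{E:transl}
{\bf Translates.} (a) Set $\La_m:=p^m\Zp^a\oplus\Zp^{n-a}$, and define
$\Phi_m:I_{2m}\to I_m$ by
\[
\Phi_m(x;e_1,\dots,e_n):=(x_{\La_m};\,p^me_1,\dots,p^me_a,e_{a+1},\dots,e_n).
\]
This is well defined because $p^{2m}\Zp^n\subset p^m\La_m$. By \eqref{Eq:ks}, up to a
common factor in $\Fp^\times$ we have
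\begin{equation}\label{Eq:dphi}
\Phi_m^*\xi_i=0\ \text{ for }i\leq a,\qquad\Phi_m^*\xi_i=\xi_i\ \text{ for }i>a.
\end{equation}

(b) Let $\rho_1,\rho_2:X'\to X$ be a Hecke correspondence. A {\em translate of level
$m$} is a connected component $Z$ of $V_{2m}\times_{\Phi_m,I_m,\rho_1}I'_m$ which
$\rho_2$ maps into $I_m^0$. It comes with a finite \'etale map $x:Z\to V_1$ and a map
$y:Z\to I_m^0$, hence with a map $Z\to P_0$.

(c) Let $\Yo$ be the finite \'etale $\Xo$-scheme which classifies subgroups $\La/p^mT$
of $N_m$ of order $p^{m(n-a)}$, together with a lift of $x_\La$ along $\rho_1$. Let
$\pi:\Yo\to\Xo$ be the projection, and let $\phi:\Yo\to\Xo$ be given by $\rho_2$. For
every $z\in\Yo(k)$, the points $\pi(z)$ and $\phi(z)$ are isogenous. The scheme
$I_{2m}\times_{I_m}I'_m$, which contains $Z$, is \'etale over $\Yo$, and on $Z$ the maps
$x$ and $y$ lift $\pi$ and $\phi$.
\end{Emp}

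The next lemma bounds the ramification of $\pi$, uniformly in $m$ and in the Hecke
correspondence.

\begin{Lem}\label{L:ram}
Let $z\in\Yo(K)$. There is a scheme $Y$ of finite type over $k$, containing $\Yo$ as an
open subscheme, such that

(i) $\pi$ and $\phi$ extend to morphisms $\pi:Y\to\ov X$ and $\phi:Y\to X^*$, and
$\pi^{-1}(\Xo)=\Yo$;

(ii) $z$ extends to an arc on $Y$;

(iii) the module $z^*\Omega_{Y/\ov X}$ is killed by an element $b\in R$ such that
$\nu(b)\leq\nu_{\pi(z)}(\partial)+\nu_{\phi(z)}(H)$.
\end{Lem}

\begin{proof}
Assume first that $A_{\pi(z)}$ has good reduction. Let $Y_0$ be the projective
$X$-scheme of finite locally free subgroups $C\subset N_m$ of order $p^{m(n-a)}$. The
map $\Ver^m$ induces an isogeny $\beta:\cG^{(p^m)}/C\to\cG$, so \ref{E:pdiv}(c) gives a
second map $Y_0\to X$. Let $Y$ be the pullback of $\rho_1$ along this map. Then (i) and
(ii) hold, and $Y$ is \'etale over $Y_0$.

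Let $C$ be the subgroup over $R$ defined by $z$, and let $b\in R$ be the derivative of
$\beta$. By \eqref{Eq:b}, we have $\nu(b)\leq\nu_{\phi(z)}(H)$. The subscheme
$C\subset N_m$ is the fiber over the origin of the flat map $N_m\to N_m/C=\ker\beta$.
The conormal module of the origin in $\ker\beta$ is $R/bR$. Hence the conormal module
$\mathcal{N}$ of $C$ in $N_m$ is killed by $b$.

Now $Y_0$ is a closed subscheme of the Hilbert scheme of $N_m$ over $X$. So for every
$R$-module $\mathcal{M}$, the module $\Hom_R(z^*\Omega_{Y/X},\mathcal{M})$ embeds into
$\Hom_{\cO_C}(\mathcal{N},\cO_C\otimes_R\mathcal{M})$, which is killed by $b$. Taking
$\mathcal{M}=z^*\Omega_{Y/X}$, we get (iii).

Assume now that $A_{\pi(z)}$ has bad reduction. Then $\pi(z)$ extends to an arc on
$\ov X\sm H$. Let $Y$ be the normalization of $\ov X\sm H$ in $\Yo$, so that (ii) holds.
The group $N_m$ is Cartier dual to the $\ov{\mathfrak{p}}$-part of the kernel of the
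$m$-th Frobenius of $A$. By \ref{E:comp}, the latter extends to a group of
multiplicative type over $\ov X\sm H$. Thus $N_m$ is unramified along $\partial$. The
abelian schemes $A_x$ and $A_{x_\La}$ have the same prime-to-$p$ Tate module, on which
inertia along $\partial$ acts unipotently, hence through a group of order prime to $p$.
Therefore $\Yo$ is tamely ramified along $\partial$. By Abhyankar's lemma, $Y$ is
\'etale locally obtained by extracting a prime-to-$p$ root of a local equation of
$\partial$. This equation kills $\Omega_{Y/\ov X}$, which gives (iii).

Finally, by \ref{E:comp}(a), the rational map $\phi$ sends the generic points of
$Y\sm\Yo$ to cusps. These lie in the affine scheme $X^*\sm H$. Since $Y$ is normal,
$\phi$ extends to a morphism $Y\to X^*\sm H$.
\end{proof}

\begin{Prop}\label{P:loj}
In the situation of \ref{E:setup}, assume that the isogenous pairs are not Zariski
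dense in $V\times W$.

Then there is an effective divisor $G$ on $P_0$, not containing $V_1\times W_1$, with
the following property. For every translate $Z$, of any level, and every $z\in Z(K)$
whose image in $P_0$ does not lie in $G$, we have
\[
\nu_z(\cI)\leq\nu_z(G).
\]
\end{Prop}

\begin{proof}
Let $O\subset V\times W$ be a non-empty open subset which contains no isogenous pair.

{\bf Step 1.} We choose local equations.

Cover $\ov X$ and $X^*$ by finitely many affine open subsets, in such a way that
$\Omega^n_{\ov X}$ is trivial on the members of the first cover. Consider a pair
$(U,U')$ of members of the two covers such that $U$ meets $V$ and $U'$ meets $W$.
Choose a generator $\vol$ of $\Omega^n_U$. Choose $g_1,\dots,g_{n-a}\in\cO(U)$ which
vanish on $V$ and generate its ideal at its generic point. Choose
$s_1,\dots,s_a\in\cI(U')$ which generate $\cI$ at the generic point of $W$. Finally,
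choose $u\in\cO(U\times U')$, not identically zero on $V\times W$, such that the locus
$\{g=0,\ s=0,\ u\neq0\}$ is contained in $O$.

{\bf Step 2.} The Jacobian of these equations does not depend on the translate.

\'Etale locally on $I_1$, write $dg_i=\sum_jg_{ij}\xi_j$, $ds_i=\sum_js_{ij}\xi_j$ and
$\vol=v\,\xi_1\wedge\dots\wedge\xi_n$. For $x\in V_1$ over $U$ and $y\in I_1^0$ over
$U'$, let $\Delta(x,y)$ be the determinant of the matrix with rows
\[
(g_{i1}(x),\dots,g_{in}(x)),\ \ i\leq n-a,\qquad
(0,\dots,0,s_{i,a+1}(y),\dots,s_{in}(y)),\ \ i\leq a,
\]
divided by $v(x)$. It is well defined up to $\Fp^\times$. So $J:=\Delta^{p-1}$ is a
regular function on the part of $V_1\times I_1^0$ lying over $U\times U'$. By
\eqref{Eq:trans}, it is a unit at the generic point $\eta$ of $V_1\times W_1$.

For a scheme $\Yo$ as in \ref{E:transl}(c), define a function $\Jac$ on
$\pi^{-1}(U)\cap\phi^{-1}(U')$ by
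\[
\pi^*(dg_1\wedge\dots\wedge dg_{n-a})\wedge\phi^*(ds_1\wedge\dots\wedge ds_a)
=\Jac\cdot\,\pi^*\vol.
\]
Hecke correspondences preserve the $\xi_i$. Hence \eqref{Eq:dphi} shows that on every
translate we have $\Jac^{p-1}=J(x,y)$.

{\bf Step 3.} We define $G$.

There are finitely many pairs $(U,U')$, and for each of them $J$ and $u$ are rational
functions on $P_0$ which are units at $\eta$. The divisors $H_y$ and $\partial_x$ do not
contain $\eta$. Since $P_0$ is projective, there is an effective divisor $G_0$ on
$P_0$, not containing $\eta$, such that
\[
G_0\geq H_y+\partial_x,\qquad G_0\geq\pm\divi(J),\qquad G_0\geq\pm\divi(u)
\]
for all pairs $(U,U')$. Set $G:=(2n+5)G_0$.

{\bf Step 4.} We apply Newton's method.

Let $z$ be as in the proposition, set $\mu:=\nu_z(G_0)$, and assume that
$\nu_z(\cI)>(2n+5)\mu$. Regard $z$ as a point of $\Yo$, and let $Y$ and $b$ be as in
Lemma~\ref{L:ram}. Then $\nu(b)\leq\mu$. The arcs $\pi(z)$ and $\phi(z)$ specialize to
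points of the closures of $V$ and $W$. So they lie in $U$ and $U'$ for one of our pairs.
Replace $Y$ by $\pi^{-1}(U)\cap\phi^{-1}(U')$, and consider the morphism
\[
f=(f_1,\dots,f_n):=(g\circ\pi,\,s\circ\phi):Y\to\mathbb{A}^n.
\]
By Steps 2 and 3, $\Jac(z)\in K$ is non-zero and $\nu(\Jac(z))\leq\mu$. In particular,
$f$ is \'etale at the generic point of $z$.

Set $\Omega:=z^*\Omega_{Y/k}$ and $\Omega_0:=z^*\pi^*\Omega_{\ov X/k}\cong R^n$. The
cokernel of $\pi^*:\Omega_0\to\Omega$ is killed by $b$. So there are
$\zeta_i\in\Omega_0$ with $b\,df_i=\pi^*\zeta_i$. Since $\pi^*$ becomes an isomorphism
over $K$, we have $\zeta_1\wedge\dots\wedge\zeta_n=b^n\Jac(z)\vol$. Thus $b^n\Jac(z)$
lies in $R$ and kills $\Omega_0/\sum_iR\zeta_i$. It follows that $c:=b^{n+1}\Jac(z)$
kills $\Omega/\sum_iR\,df_i=z^*\Omega_{Y/\mathbb{A}^n}$. Moreover,
$\nu(c)\leq(n+2)\mu$.

We have $g(\pi(z))=0$, while each $s_i(\phi(z))$ has valuation at least
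\[
\nu_z(\cI)\geq2\nu(c)+\mu+1.
\]
By Lemma~\ref{L:newton}, there is $z'\in Y(R)$ such that $f(z')=0$ and
$z'\equiv z\bmod t^{\mu+1}$. Since $\nu(u(z))\leq\mu$, we have $u(z')\neq0$. So
$(\pi,\phi)$ maps the generic point of $z'$ into $O$.

Thus the preimage of $O$ in $\Yo$ is non-empty. Being of finite type over $k$, it has a
$k$-point, whose image in $O$ is an isogenous pair. This contradicts the choice of $O$.
\end{proof}

\section{Proof of the main theorem}

\begin{Emp}\label{E:red}
{\bf Reduction steps.} (a) We may assume that $\dim V+\dim W=n$. Indeed, every
non-empty open subset of $V\times W$ contains a pair $(x,y)$ of ordinary points, and we
can replace $V$ and $W$ by subvarieties through $x$ and $y$ whose dimensions add up
to~$n$.

(b) By symmetry, we may assume that $a:=\dim V\leq n/2$. If $a=0$, the theorem follows
from \ref{E:hecke}(b).

(c) Replacing $V$ and $W$ by open subsets, we may assume that they are smooth and
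contained in $\Xo$. Thus we are in the situation of \ref{E:setup}.
\end{Emp}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Assume that the isogenous pairs are not dense, and let $G$ be as in
Proposition~\ref{P:loj}.

{\bf Step 1.} We fix a blow-up.

Let $P\to P_0$ be the normalized blow-up of the product of the ideals $\cI$ and
$\cI+\cO(-G)$. On $P$, these ideals define effective divisors $E$ and $E'$, and
\[
E=E'+D,\qquad G=E'+D',
\]
where $D$ and $D'$ are disjoint effective divisors. Over the generic point of
$V_1\times W_1$, the map $P\to P_0$ is the blow-up of the smooth subvariety
$V_1\times W_1$ of codimension $a$, and $D$ is its exceptional divisor.

Choose $d$ such that $\cI(dH)$ and $\cI((d-1)H)$ are globally generated on $X^*$. Then
$L:=dH_y-E$ and $L-H_y$ are base point free. Set $B:=H_x+H_y+B_0$, where $B_0$ is an
effective ample divisor such that $B+D$ is nef. Set
\[
\gamma:=(np)^{a-n}(H^a\cdot V_1)(H^{n-a}\cdot W_1).
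\]
Since $H$ is ample on $X^*$, we have $\gamma>0$. Let $\eps>0$ be given by
Proposition~\ref{P:siu}. Note that $d$ and $\eps$ are fixed before we choose the level.

{\bf Step 2.} We construct a nef divisor $M$ for every level $m\geq1$.

Set $\La'_m:=\Zp^a\oplus p^m\Zp^{n-a}$. Choose a normal projective compactification
$\ov I_m\supset I_m^0$ which maps to $\ov I_1$, and on which $y\mapsto y_{\La'_m}$
extends to a morphism to $X^*$. Let $H'$ be the pullback of $H$ under this morphism. Let
$P_m$ be the normalization of the main component of
$P\times_{P_0}(\ov V_1\times\ov I_m)$, with projection $f:P_m\to P$. Set
\[
M:=H_x+p^{-m}H'.
\]
Then $M$ is nef, and $M\leq H_x+H_y\leq B$ by Lemma~\ref{L:hasse}(a),(b).

Over each generic point of $V_1\times W_m$, the divisor $f^*D$ is a projective space of
dimension $a-1$, on which $L$ has degree one. The remaining components of $f^*D$
contribute non-negatively to $M^n\cdot L^{a-1}\cdot D$. Since $M$ comes from
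$\ov V_1\times\ov I_m$, the projection formula gives
\[
M^n\cdot L^{a-1}\cdot D\geq M^n\cdot(V_1\times W_m)
\geq p^{-m(n-a)}(H^a\cdot V_1)\big((H')^{n-a}\cdot W_m\big).
\]
The degree of $W_m\to W_1$ equals $\deg f$. So by Proposition~\ref{P:growth}, applied to
$W_1$ and $\Sigma=\{a+1,\dots,n\}$, the right-hand side is at least $\gamma\deg f$. Thus
Proposition~\ref{P:siu} applies and gives a closed subset $\Xi\subsetneq P_m$.

{\bf Step 3.} We choose a translate.

By Proposition~\ref{P:growth}, applied to $V_1$ and $\Sigma=\{1,\dots,a\}$, some
connected component $V'$ of $V_{2m}$ satisfies
\begin{equation}\label{Eq:big}
H_{\La_m}^a\cdot V'\geq(p^{m-1}/n)^a\,H^a\cdot V'.
\end{equation}
By \ref{E:hecke}(b) and the irreducibility of $I_m^0$, the Hecke orbit of every point of
$\Phi_m(V'(k))$ meets $I_m^0$ in a dense subset. Hence the images of the translates of
level $m$ lying over $V'$ have dense union in $V_1\times I_m^0$. So there is such a
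translate $Z$ whose generic point maps to the locus where $P_m$ is isomorphic to
$V_1\times I_m^0$, and outside $\Xi$, $E$ and $G$. Let $\Gm\subset P_m$ be the closure of
its image. Then $\dim\Gm=a$.

We claim that $\Gm$ is disjoint from $f^{-1}(D)$. Otherwise there is a point
$z\in Z(K)$, whose image lies outside $E$ and $G$ and specializes to a point of $D$.
Then $\nu_z(D)>0$ and $\nu_z(D')=0$, so $\nu_z(\cI)=\nu_z(E)>\nu_z(G)$. This contradicts
Proposition~\ref{P:loj}. Therefore
\begin{equation}\label{Eq:final}
M\cdot L^{a-1}\cdot\Gm\geq\eps\,B\cdot L^{a-1}\cdot\Gm.
\end{equation}

{\bf Step 4.} We compare the two sides of \eqref{Eq:final}.

We compute on a suitable normal projective model of $Z$, which maps onto $\Gm$. Hecke
correspondences preserve the Hasse divisor, so $H_y=H_{\La_m}$ on this model. In the
basis of $\La_m$ used to define $\Phi_m$, the sublattice $\La'_m$ is $p^m\Zp^n$. Hence
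$H'=p^mH_x$ by Lemma~\ref{L:hasse}(b), that is, $M=2H_x$. Also
$L\leq dH_y\leq dp^mH_x$. Thus
\[
M\cdot L^{a-1}\cdot\Gm\leq2(dp^m)^{a-1}\,H_x^a\cdot\Gm.
\]
On the other hand, $B-H_y$ and $L-H_y$ are nef, and $Z\to V'$ is finite and surjective.
So \eqref{Eq:big} gives
\[
B\cdot L^{a-1}\cdot\Gm\geq H_y^a\cdot\Gm\geq(p^{m-1}/n)^a\,H_x^a\cdot\Gm.
\]
Since $H_x^a\cdot\Gm>0$, inequality \eqref{Eq:final} implies that
$p^m\leq2d^{a-1}(np)^a/\eps$. This fails for large $m$, and the theorem is proved.
\end{proof}

\end{document}
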